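\documentclass[a4paper,11pt]{amsart}
\usepackage[top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\sprod}{\langle}{\rangle}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\re}{Re}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
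\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\obs}{\mathrm{obs}}

\title[Spectral inequalities and abnormal curves]{A geometric control condition for spectral inequalities of sub-Laplacians and applications to null-controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study from which open sets a real analytic sub-Laplacian on a closed manifold satisfies the spectral inequality with the elliptic constant $Ce^{C\sqrt\lambda}$. The answer is a geometric control condition in which abnormal extremals take the place of geodesics. We prove that it is always necessary for every characteristic covector to reach the closure of the sensor set along an abnormal extremal. We also prove that it is always sufficient for every such covector to reach the set itself along regular ones. This yields a characterisation for all distributions with Levi form of constant rank, and for Baouendi-Grushin operators of any step that degenerate on a hypersurface. In particular, there is a nowhere elliptic sub-Laplacian whose heat equation is null-controllable from every non-empty open set in every positive time. On analytic contact manifolds, by contrast, every non-dense control support requires a positive minimal time.
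\end{abstract}

\maketitle

\section{Introduction}

A non-negative selfadjoint operator $\cL$ in $L^2(M)$ satisfies a \emph{spectral inequality} with exponent $\eta$ from a set $\omega\subset M$ if
\begin{equation}\label{eq:general}
\norm f_{L^2(M)}\le Ce^{C\lambda^\eta}\norm f_{L^2(\omega)},\quad f\in\cE_\lambda,\ \lambda\ge0,
\end{equation}
where $\cE_\lambda$ is its spectral subspace for the interval $[0,\lambda]$. Such an estimate makes the equation $(\partial_t+\cL^s)u=\mathbf 1_\omega F$ null-controllable in every positive time as soon as $s>\eta$. For the Laplacian on a closed manifold, it holds with $\eta=1/2$ from every non-empty open set \cite{LR,JL}.

For hypoelliptic sums of squares, most known results concern the failure of this elliptic behaviour. Alphonse and Seelmann \cite{AS} found that for the Baouendi-Grushin operator $\Delta_x+\abs x^{2\gamma}\Delta_y$, controlled from thick strips away from $\{x=0\}$, the critical power is $s=(1+\gamma)/2$. Laurent and L\'eautaud \cite{LL} proved \eqref{eq:general} with $\eta=k/2$ for the eigenfunctions of any analytic sub-Laplacian of step $k$, and showed on Baouendi-Grushin operators that this cannot be improved in general. For $s=1$ one finds minimal times, or no null-controllability at all. See \cite{BCG,BC,Ko} and, for recent results on minimal times, \cite{BHT,HWY,Va}.

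In this work we identify a geometric condition that governs whether the elliptic exponent $\eta=1/2$ survives. High frequencies of functions in $\cE_\lambda$ concentrate on the characteristic set of $\cL$, and inside this set they travel along the \emph{abnormal extremals} of sub-Riemannian geometry. The condition is that these curves reach $\omega$. It resembles the condition of Bardos, Lebeau and Rauch \cite{BLR}, although it concerns a parabolic equation. To our knowledge, no such criterion has been given before.

Abnormal extremals are known to carry singularities of subelliptic waves \cite{Me,Le}, and analytic singularities are known to propagate along the null leaves of certain characteristic manifolds \cite{GSS}. These results are qualitative. We need propagation at a cost $e^{C\sqrt\lambda}$, uniformly over frequencies as large as $\lambda^{k/2}$. To obtain it, we quantise the abnormal flow and show that functions in $\cE_\lambda$ are analytic vectors for the resulting unitary group. The idea of proving analyticity by commutators is due to Nelson \cite{Ne}. Conjugation by exponential weights goes back to Combes and Thomas \cite{CT}; see \cite{Ma} for its microlocal form. We develop the required analytic calculus from scratch.

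\subsubsection*{Outline of the work}
The results and some examples are stated in Section~\ref{sec:results}. The spectral inequality is proved in Section~\ref{sec:spectral}, and the lower bounds on the control cost in Section~\ref{sec:control}. Appendix~\ref{sec:app} contains the commutator estimate used in both.

\subsubsection*{Notations}
\begin{enumerate}
\item $M$ is a closed connected real analytic Riemannian manifold of dimension $d$, with Laplacian $\Delta_M$, and $\abs D=\sqrt{-\Delta_M}$. We integrate against the Riemannian volume; every positive analytic density is of this form. The norm of $L^2(M)$ and the corresponding operator norm are written $\norm\cdot$.
\item Points of $T^*M$ are written $\rho=(x,\xi)$, and $\sprod\xi^2=1+\abs\xi^2$. The Hamiltonian vector field of $a$ is $H_a$, and $\{a,b\}=H_ab$.
\item $\cP$ is the algebra of real functions on $T^*M$ that are polynomial in $\xi$ with analytic coefficients.
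\item We fix an analytic embedding $M\subset\RR^N$ \cite{Gr}, with coordinates $x_1,\dots,x_N$, and let $Z_i$ be the tangential part of $\partial_{x_i}$. Every analytic vector field is a combination of the $Z_i$ with analytic coefficients.
\end{enumerate}

\section{Statement of the main results}\label{sec:results}

Let $X_1,\dots,X_m$ be real analytic vector fields on $M$ whose brackets of length at most $k$ span $TM$. We consider the sub-Laplacian
\[
\cL=\sum_{j=1}^mX_j^*X_j ,
\]
which is non-negative and selfadjoint with discrete spectrum. With $p_j(x,\xi)=\xi(X_j(x))$ and $p=(p_1,\dots,p_m)$, its characteristic set is
\[
\Sigma=\{(x,\xi)\in T^*M\colon \xi\ne0,\ p(x,\xi)=0\}.
\]

\subsection{Spectral inequalities for sub-Laplacians}

\begin{dfn}
An \emph{abnormal extremal} of length at most $\ell$ is a Lipschitz curve $\rho\colon[0,\ell]\to\Sigma$ such that $\dot\rho=\sum_ju_jH_{p_j}(\rho)$ almost everywhere, for some measurable $u$ with $\abs u\le1$.

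Let $\cI$ be the ideal of $\cP$ generated by $p_1,\dots,p_m$. A \emph{regular extremal} is an integral curve in $\Sigma$ of a vector field $H_q$ with
\begin{equation}\label{eq:regular}
q\in\cI\quad\text{and}\quad\{q,p_j\}\in\cI,\quad j=1,\dots,m.
\end{equation}
A \emph{regular chain} is a finite concatenation of regular extremals, possibly reduced to a point. We call $\cL$ \emph{regular} if any two covectors joined by an abnormal extremal are also joined by a regular chain.
\end{dfn}

If $q=\sum_jv_jp_j$, then $H_q=\sum_jv_jH_{p_j}$ on $\Sigma$. Regular extremals are therefore abnormal, up to parametrisation. Our main result holds in any step.

\begin{thm}\label{thm:main}
Let $\omega\subset M$ be open and non-empty. Suppose that every $\rho\in\Sigma$ is joined by a regular chain to a covector over $\omega$. Then there is $C>0$ such that
\begin{equation}\label{eq:LR}
\norm f\le Ce^{C\sqrt\lambda}\norm f_{L^2(\omega)},\quad f\in\cE_\lambda,\ \lambda\ge0.
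\end{equation}
\end{thm}

The \emph{Levi form} is the skew-symmetric matrix $B=(\{p_i,p_j\})_{i,j}$, considered on $\Sigma$.

\begin{prop}\label{prop:rank}
If the $X_j$ span a distribution of constant rank and $B$ has constant rank on $\Sigma$, then $\cL$ is regular.
\end{prop}

This covers contact, quasi-contact and fat distributions, and all distributions of rank three and step two.

\subsection{Exact null-controllability}
We consider the equation
\begin{equation}\label{eq:heat}\tag{$E_s$}
\partial_tu+\cL^su=\mathbf 1_\omega F,\qquad u(0)=u_0\in L^2(M).
\end{equation}
By duality, it is null-controllable in time $T$ with controls in $L^2$ if and only if there is a finite constant $C_\obs$ such that
\[
\norm{e^{-T\cL^s}f}\le C_\obs\Bigl(\int_0^T\norm{e^{-t\cL^s}f}^2_{L^2(\omega)}\,\dd t\Bigr)^{1/2},\quad f\in L^2(M).
\]
The best constant $C_\obs(T)\in(0,+\infty]$ is the control cost. By the Lebeau-Robbiano method, in the form of \cite[Theorem~2.8]{NTTV}, inequality \eqref{eq:LR} implies
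\begin{equation}\label{eq:cost}
C_\obs(T)\le C\exp\bigl(CT^{-1/(2s-1)}\bigr),\quad 0<T\le1,\ s>1/2 .
\end{equation}

\begin{cor}\label{cor:control}
Under the hypothesis of Theorem~\ref{thm:main}, equation \eqref{eq:heat} is null-controllable from $\omega$ in every positive time for all $s>1/2$, and \eqref{eq:cost} holds.
\end{cor}

The converse needs no regularity assumption. Let $\ell(\rho,\omega)\in[0,+\infty]$ be the infimum of the lengths of abnormal extremals from $\rho$ to a covector over $\overline\omega$, and set $\ell(\omega)=\sup_{\rho\in\Sigma}\ell(\rho,\omega)$.

\begin{thm}\label{thm:necessary}
Let $s=1$ and $\Sigma\neq\emptyset$. For every open set $\omega\subset M$,
\[
\liminf_{T\to0^+}\,T\log C_\obs(T)\ge\frac{\ell(\omega)^2}4 .
\]
In particular, \eqref{eq:LR} can only hold if every $\rho\in\Sigma$ is joined to a covector over $\overline\omega$ by an abnormal extremal.
\end{thm}

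This is an analogue of Miller's bound \cite{Mi} for the Laplacian, with the abnormal distance in place of the Riemannian one. As for waves, the sufficient condition involves $\omega$ and the necessary one involves $\overline\omega$. The gap disappears in the following formulation. The \emph{abnormal leaf} of $\rho\in\Sigma$ is the projection to $M$ of the set of covectors joined to $\rho$ by abnormal extremals.

\begin{cor}\label{cor:iff}
Let $\cL$ be regular and let $S\subset M$ be closed and non-empty. The following are equivalent.
\begin{enumerate}
\item[$(i)$] Inequality \eqref{eq:LR} holds for every open set $\omega\supset S$.
\item[$(ii)$] For every open set $\omega\supset S$, the heat equation $(E_1)$ is null-controllable in every time $T\in(0,1]$, at a cost at most $Ce^{C/T}$.
\item[$(iii)$] The closure of every abnormal leaf meets $S$.
\end{enumerate}
In particular, \eqref{eq:LR} holds from all non-empty open sets if and only if every abnormal leaf is dense.
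\end{cor}

Indeed, $(iii)\Rightarrow(i)$ is Theorem~\ref{thm:main} and $(i)\Rightarrow(ii)$ is \eqref{eq:cost}. If the closure of a leaf misses $S$, then Theorem~\ref{thm:necessary}, applied to a small neighbourhood of $S$, contradicts $(ii)$.

Where the Levi form is non-degenerate, null-controllability itself fails in small time.

\begin{thm}\label{thm:time}
Suppose that the $X_j$ span a distribution of constant rank $r$, and that $B$ has rank $r$ at some $\rho_0\in\Sigma$ over $M\setminus\overline\omega$. Then there is $T_*>0$ such that $(E_1)$ is not null-controllable from $\omega$ in any time $T<T_*$. This applies to every non-dense open subset of an analytic contact manifold.
\end{thm}

For the Heisenberg group, a positive minimal time was found in \cite{BC}.

\subsection{Examples}

\begin{ex}[Baouendi-Grushin operators]
On $\TT^{d_1}_x\times\TT^{d_2}_y$, consider
\[
\cL=-\Delta_x-a(x)^{2\gamma}\Delta_y,
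\]
where $\gamma\ge1$ is an integer and $a$ is real analytic, with $\dd a\ne0$ on $\{a=0\}$. In the dual variables $(\xi,\eta)$ we have $\Sigma=\{a=0,\ \xi=0,\ \eta\ne0\}$, and $y$ and $\eta$ are constant along abnormal extremals. The functions $q=(\partial_ia)\xi_j-(\partial_ja)\xi_i$ satisfy \eqref{eq:regular}, and their flows act transitively on each connected component $\Gamma$ of $\{a=0\}$. Hence $\cL$ is regular, with leaves $\Gamma\times\{y\}$.

It follows that the heat equation is null-controllable in every time from $\omega'\times\TT^{d_2}$ as soon as the open set $\omega'$ \emph{meets} each $\Gamma$, however large $\gamma$ is. If $d_1\ge2$ and $\{a=0\}$ is connected, one arbitrarily small ball $\omega'$ is enough, although almost all of the degeneracy set is then uncontrolled.
\end{ex}

\begin{ex}[A nilmanifold]\label{ex:nil}
Equip $\RR^3\times\RR^3$ with the law $(x,z)(x',z')=(x+x',z+z'+x\times x')$, and let $M=\ZZ^6\backslash\RR^6$. The left-invariant fields $X_v=v\cdot\partial_x+(x\times v)\cdot\partial_z$ satisfy $[X_v,X_w]=2(v\times w)\cdot\partial_z$. Let $\cL=-\sum_{j=1}^3X_{e_j}^2$. The variable $\eta$ dual to $z$ is conserved and the Levi form has kernel $\RR\eta$. So $\cL$ is regular, and its leaves are the orbits of the fields $X_\eta$, $\eta\ne0$. If $\omega$ is the preimage of $\omega'\subset\TT^3_x$, the hypothesis of Theorem~\ref{thm:main} says that every geodesic of $\TT^3$ meets $\omega'$. This is the classical condition for controlling waves on $\TT^3$.
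\end{ex}

\begin{ex}[Null-controllability from every open set]
In Example~\ref{ex:nil}, fix $\eta_0\in\RR^3$ with rationally independent coordinates and a basis $w_1,w_2$ of $\eta_0^\perp$. Consider
\[
\cL=-\sum_{j=1}^3X_{e_j}^2-(w_1\cdot\partial_z)^2-(w_2\cdot\partial_z)^2 .
\]
This operator is nowhere elliptic, and $\eta\in\RR\eta_0$ on $\Sigma$. It is regular, and its leaves are the orbits of $X_{\eta_0}$. They are all dense, because a nilflow is minimal when the induced flow on the base torus is minimal \cite{AGH}. Hence \eqref{eq:LR} and \eqref{eq:cost} hold from \emph{every} non-empty open set.
\end{ex}

\begin{rk}
In Theorem~\ref{thm:main}, regular chains cannot be replaced by arbitrary abnormal extremals. On $\TT^3$, take $\cL=-\Delta_x-a(x)^2\partial_y^2$ with $a=\sin x_2\,(\sin^2x_1+\sin^2x_2)$, and $\omega=\{\abs{\sin x_1}>1/2\}$. Every characteristic covector reaches $\omega$ along an abnormal $x_1$-circle. A test function at scale $n^{-1/4}$ shows that the ground state $\psi_n$ of $-\Delta_x+n^2a^2$ has energy $O(n^{1/2})$. On the other hand, $-\partial_{x_2}^2+n^2a^2\ge cn$ where $\abs{\sin x_1}\ge1/4$. Agmon's estimate in $x_1$ then shows that the eigenfunction $e^{iny}\psi_n$ is $O(e^{-c\sqrt n})$ in $L^2(\omega)$, which is incompatible with \eqref{eq:LR}.
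\end{rk}

\section{Spectral inequalities from regular extremals}\label{sec:spectral}

This section contains the proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:rank}. We write $P_j=-iX_j$ and $\norm{Xv}^2=\sum_j\norm{X_jv}^2$. The subelliptic estimate of \cite{RS} gives, for $\mu\ge1$,
\begin{equation}\label{eq:sub}
\norm f_{H^{1/k}}\le C\mu\norm f\quad\text{for }f\in\cE_{\mu^2},\qquad\text{hence}\qquad\dim\cE_{\mu^2}\le C\mu^{kd}.
\end{equation}
The second bound follows from the min-max principle and Weyl's law for $\Delta_M$.

\subsection{An algebra of semiclassical operators}
Let $h\in(0,1]$. Denote by $\Diff^j$ the set of finite sums $\sum_{i\ge0}h^iD_i$, where $D_i$ is an $h$-independent differential operator with analytic coefficients and order at most $\min(i,j)$. We give these operators the order $j$, and give
\[
R=(1-h^2\Delta_M)^{-1}
\]
the order $-2$. Let $\cA^j$ be the linear span of all products of such operators with total order at most $j$. Its elements are semiclassical pseudodifferential operators of order $j$, see \cite[Chapter~14]{Z}. Their principal symbols form the space $\cR^j$ of functions $a\sprod\xi^{-2n}$, where $a$ is a polynomial in $\xi$ of degree at most $2n+j$ with complex analytic coefficients. We use three properties.
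\begin{enumerate}
\item[(A1)] $\cA^j$ is stable under adjoints, and $\frac ih[\cA^{j},\cA^{l}]\subset\cA^{j+l-1}$. The symbol of $\frac ih[A,A']$ is the Poisson bracket of the symbols.
\item[(A2)] An element of $\cA^j$ with zero principal symbol belongs to $h\cA^j$.
\item[(A3)] If $A\in\cA^0$ has symbol $a$, then $\re\sprod{Av,v}\le(\sup\re a+Ch)\norm v^2$.
\end{enumerate}
Property (A1) follows from the Leibniz rule and the identity $[R,D]=R[h^2\Delta_M,D]R$. By (A1), every element of $\cA^j$ equals, modulo $h\cA^j$, an operator $DR^n$ with $D\in\Diff^{2n+j}$. This reduces (A2) to differential operators, for which it is clear. Property (A3) is the sharp G\aa rding inequality.

A real symbol $g,q,b,\dots\in\cR^0$ always comes with a selfadjoint operator in $\cA^0$ having this symbol, denoted by the corresponding capital letter. (The Levi form plays no role before Section~\ref{ssec:rank}.) For fixed $h$ these operators are bounded on all Sobolev spaces, which justifies the computations below.

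Analyticity enters through the next lemma, proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:conj}
Let $G\in\cA^0$ and $A\in\cA^1$. There are $s_0,C>0$ such that for $h\in(0,1]$ and $\abs s\le s_0$,
\[
\Bigl\lVert e^{sG/h}Ae^{-sG/h}-A-\frac sh[G,A]\Bigr\rVert\le Cs^2 .
\]
The constants are uniform for $G$ and $A$ in bounded subsets of finite-dimensional subspaces.
\end{lem}

In what follows, $s_0$ and $C$ may depend on the operators involved, but never on $h$, $\tau$ or $\mu$.

\begin{lem}\label{lem:weights}
Let $G_t$, $t\in[0,1]$, be a polynomial in $t$ with selfadjoint coefficients in $\cA^0$, and let $B,Q\in\cA^0$ be selfadjoint. Then, for $1\le\tau\le s_0/h$ and $w\in L^2(M)$,
\[
\norm{e^{\tau G_1}e^{\tau B+iQ/h}w}\le\exp\Bigl(\tau\sup_{t,\rho}\bigl(\partial_tg_t+b-\{q,g_t\}\bigr)+C\tau^2h\Bigr)\norm{e^{\tau G_0}w}.
\]
\end{lem}

\begin{proof}
The function $v(t)=e^{\tau G_t}e^{t(\tau B+iQ/h)}w$ satisfies $v'=Av$ with
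\[
A=\tau\int_0^1e^{\sigma\tau G_t}\dot G_te^{-\sigma\tau G_t}\,\dd\sigma+e^{\tau G_t}\Bigl(\tau B+\frac ihQ\Bigr)e^{-\tau G_t}.
\]
By Lemma~\ref{lem:conj}, $A=iQ/h+\tau\bigl(\dot G_t+B+\frac ih[G_t,Q]\bigr)+O(\tau^2h)$. The first term is skew-adjoint, and the claim follows from (A3) and Gronwall's lemma.
\end{proof}

The choices $G_t=(1-t)G'+tG$, $B=Q=0$ and $G_t=G'+(1-t)G$, $B=G$, $Q=0$ give, respectively,
\begin{align}
\norm{e^{\tau G}w}&\le e^{\tau\sup(g-g')+C\tau^2h}\norm{e^{\tau G'}w},\label{eq:compare}\\
\norm{e^{\tau G'}e^{\tau G}w}&\le e^{C\tau^2h}\norm{e^{\tau(G'+G)}w}.\label{eq:product}
\end{align}

\subsection{Weighted estimates on spectral subspaces}
Set $\cJ=\sum_j\cR^{-1}p_j\subset\cR^0$. By (A2), an operator in $\cA^0$ with symbol in $\cJ$ has the form
\begin{equation}\label{eq:ideal}
h\sum_{l=0}^mA_lP_l,\qquad A_l\in\cA^0,\quad P_0:=1 .
\end{equation}

\begin{lem}\label{lem:form}
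Let $g\in\cR^0$ be real, and let $\cL_\tau=e^{\tau G}\cL e^{-\tau G}$ with $\tau\in\RR$, $\abs\tau h\le s_0$. Let $v\in C^\infty(M)$.
\begin{enumerate}
\item[$(i)$] With $W_j=i[P_j,G]\in\cA^0$, whose symbol is $\{p_j,g\}$,
\[
\re\sprod{\cL_\tau v,v}\ge\tfrac12\norm{Xv}^2-\tau^2\sum_j\norm{W_jv}^2-C\abs\tau^3h\norm v^2 .
\]
\item[$(ii)$] If $\{g,p_j\}\in\cJ$ for all $j$, then $\re\sprod{\cL_\tau v,v}\ge\frac12\norm{Xv}^2-\norm v^2$.
\end{enumerate}
\end{lem}

\begin{proof}
With $P_j(\tau)=e^{\tau G}P_je^{-\tau G}$ we have
\[
\sprod{\cL_\tau v,v}=\sum_j\sprod{P_j(\tau)v,P_j(-\tau)v}.
\]
Lemma~\ref{lem:conj} for $A=hP_j$ gives $P_j(\tau)=P_j+i\tau W_j+O(\tau^2h)$. Since $\re\sprod{a+b,a-b}=\norm a^2-\norm b^2$, assertion $(i)$ follows from Young's inequality.

In case $(ii)$, formula \eqref{eq:ideal} applied to $h^{-1}[G,hP_j]$ gives $[G,P_j]=h\sum_{l=0}^mA_{jl}P_l$. Therefore
\[
\partial_\tau P_j(\tau)v=h\sum_{l=0}^m\bigl(e^{\tau G}A_{jl}e^{-\tau G}\bigr)P_l(\tau)v .
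\]
The operators in parentheses are uniformly bounded by Lemma~\ref{lem:conj}. Gronwall's lemma yields $\norm{P_j(\tau)v-P_jv}\le C\abs\tau h(\norm{Xv}+\norm v)$, and $(ii)$ follows once $s_0$ is small enough.
\end{proof}

The first part of the next statement is the Bernstein inequality on which the proof rests. Along a regular flow, functions in $\cE_{\mu^2}$ grow in complex time like functions of frequency $\mu$, whatever their actual frequency.

\begin{prop}\label{prop:bernstein}
Let $\mu\ge1$ and $f\in\cE_{\mu^2}$.
\begin{enumerate}
\item[$(i)$] If $q\in\cJ$ is real and $\{q,p_j\}\in\cJ$ for all $j$, then $\norm{e^{itQ/h}f}\le Ce^{C\mu}\norm f$ for all complex $t$ with $\abs{\operatorname{Im}t}\le s_0$.
\item[$(ii)$] If $g\in\cJ$ is real and $\mu\le\tau\le s_0/h$, then $\norm{e^{\tau G}f}\le C\mu^{kd}e^{C\tau^2h}\norm f$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:sub}, it suffices to prove these bounds, without the factor $\mu^{kd}$, for an eigenfunction $\phi$ with eigenvalue $\lambda\le\mu^2$.

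$(i)$ Since $e^{itQ/h}$ is unitary for real $t$, we only need to consider $v(s)=e^{sQ/h}\phi$ with $s$ real. It is an eigenfunction of $e^{sQ/h}\cL e^{-sQ/h}$, so Lemma~\ref{lem:form}\,$(ii)$ gives $\norm{Xv}\le C\mu\norm v$. By \eqref{eq:ideal}, $\norm{v'}=h^{-1}\norm{Qv}\le C\mu\norm v$, and we integrate.

$(ii)$ For $v(\sigma)=e^{\sigma G}\phi$ with $0\le\sigma\le\tau$, Lemma~\ref{lem:form}\,$(i)$ gives $\norm{Xv}\le C\tau\norm v$. Hence $\norm{v'}=\norm{Gv}\le C\tau h\norm v$, and we integrate again.
\end{proof}

\subsection{Exponential smallness of high frequencies}
We first fix a class of weights. The map
\[
\iota(x,\xi)=\bigl(x,\ \sprod\xi^{-2},\ \xi(Z_1)\sprod\xi^{-2},\dots,\xi(Z_N)\sprod\xi^{-2}\bigr)
\]
embeds $T^*M$ in $\RR^{2N+1}$. The closure $\XX$ of its image is compact and consists of $T^*M$ and one point at infinity in each fibre. Let $\cG\subset\cR^0$ be the real algebra generated by the components of $\iota$ and the analytic functions on $M$. It is dense in $C(\XX)$.

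Any $g\in C_c^\infty(T^*M)$ is a smooth function of $\iota$. Approximating this function in $C^1$ by polynomials, we obtain $\tilde g\in\cG$ such that $\tilde g-g$ and $\{a,\tilde g-g\}$ are uniformly small, for finitely many given $a\in\cR^1$. Indeed, $\{a,\iota\}$ is bounded. The same works with an additional parameter $t\in[0,1]$.

\begin{prop}\label{prop:high}
Under the hypothesis of Theorem~\ref{thm:main}, there is $K\ge1$ with the following property. If $\mu\ge1$ and $K\mu\le\tau\le\Lambda/K$, then every $f\in\cE_{\mu^2}$ with $\norm f=1$ and $\norm f_{L^2(\omega)}\le e^{-\tau}$ satisfies
\[
\norm{\mathbf 1_{[\Lambda,2\Lambda)}(\abs D)f}\le e^{-\tau/K}.
\]
\end{prop}

\begin{proof}
Suppose not, and take a sequence of counterexamples $(\mu,\tau,\Lambda,f)$ with $K\to\infty$. We omit the index and set $h=1/\Lambda$. Along the sequence,
\[
\tau\to\infty,\qquad\mu/\tau\to0,\qquad\tau h\to0 .
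\]
For $g\in\cG$ define
\[
\Theta(g)=\limsup\frac1\tau\log\norm{e^{\tau G}f}.
\]
By \eqref{eq:compare}, this does not depend on the choice of $G$, and $\Theta(g)\le\Theta(g')+\max(g-g')$. Hence $\Theta$ extends continuously to $C(\XX)$, with $\Theta(0)=0$ and $\Theta(g)\le\max g$. The closed set
\[
\cZ=\{\rho\in\XX\colon g(\rho)\le\Theta(g)\text{ for all }g\in C(\XX)\}
\]
describes where $f$ is not exponentially small at the rate $\tau$.

\smallskip
\emph{Step 1: if $\Theta(g)=\max g$, then $g$ attains its maximum at a point of $\cZ$.}
We show that for every $g\in C(\XX)$ there is $\rho\in\XX$ with
\begin{equation}\label{eq:support}
\Theta(g+g')\ge\Theta(g)+g'(\rho)\quad\text{for all }g'\in C(\XX).
\end{equation}
By density and compactness we may assume that $g,g'\in\cG$. Pass to a subsequence realising the upper limit $\Theta(g)$, and let $v=e^{\tau G}f/\norm{e^{\tau G}f}$. By (A3), along a further subsequence there is a probability measure $\nu$ on $\XX$ with $\sprod{G'v,v}\to\int g'\,\dd\nu$ for all $g'\in\cG$. Choose $\rho$ in the support of $\nu$.

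Applied to the powers of $G'$, this convergence shows that the spectral measure of $G'$ in the state $v$ tends weakly to the image of $\nu$ under $g'$. The latter charges every neighbourhood of $g'(\rho)$. Hence $\liminf\tau^{-1}\log\norm{e^{\tau G'}v}\ge g'(\rho)$, and \eqref{eq:support} follows from \eqref{eq:product}.

If $\Theta(g)=\max g$, the choice $g'=-g$ gives $g(\rho)=\max g$. Then \eqref{eq:support} says precisely that $\rho\in\cZ$.

\smallskip
\emph{Step 2: $\cZ$ contains no point over $\omega$.}
Given $x_0\in\omega$, take an analytic function $b\le1$ on $M$ with $b(x_0)>0$ and $b\le0$ outside $\omega$. Then $\norm{e^{\tau b}f}\le1+e^\tau\norm f_{L^2(\omega)}\le2$, so that $\Theta(b)\le0<b(x_0)$.

\smallskip
\emph{Step 3: $p$ vanishes on $\cZ\cap T^*M$.}
The function $g=\abs p^2\sprod\xi^{-4}$ lies in $\cG\cap\cJ$. Proposition~\ref{prop:bernstein}\,$(ii)$ gives $\Theta(g)\le0$, so $g$ vanishes on $\cZ$.

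\smallskip
\emph{Step 4: a regular extremal that meets $\cZ$ is contained in $\cZ$.}
Let $q_0$ satisfy \eqref{eq:regular} and set $q=q_0\sprod\xi^{-2n}$. For large $n$, both $q$ and the $\{q,p_j\}$ lie in $\cJ$, and the flow $\Phi_t$ of $H_q$ is complete. On $\Sigma$ we have $H_q=\sprod\xi^{-2n}H_{q_0}$, so the two fields have the same orbits there.

Let $\rho_0\in\Sigma$ and suppose that $\Phi_{t_1}(\rho_0)\notin\cZ$ for some $t_1\ne0$. We have to show that $\rho_0\notin\cZ$. Choose $g\in C_c^\infty(T^*M)$ with $0\le g\le1=g(\rho_0)$, and a compact interval $I\not\ni0$ around $t_1$, such that $\Phi_t(\operatorname{supp}g)$ misses $\cZ$ for $t\in I$. By Step~1 and continuity in $t$, there is $c>0$ with
\[
\Theta(g\circ\Phi_{-t})\le1-c,\quad t\in I .
\]
Take $\tilde g\in\cG$ with $\abs{\tilde g-g}\le\eps$, and consider the subharmonic functions
\[
U(t)=\frac1\tau\log\norm{e^{\tau\tilde G}e^{itQ/h}f},\qquad\abs{\operatorname{Im}t}\le s_0 .
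\]
By Proposition~\ref{prop:bernstein}\,$(i)$ and $\mu/\tau\to0$, we have $U\le1+\eps+o(1)$ uniformly in this strip, whose width does not depend on $\eps$.

Now fix $t\in I$. The family $g_\sigma=g\circ\Phi_{(\sigma-1)t}$, $\sigma\in[0,1]$, solves $\partial_\sigma g_\sigma=\{tq,g_\sigma\}$. Approximate it by polynomials in $(\sigma,\iota)$ as explained above, and apply Lemma~\ref{lem:weights} with $tQ$ in place of $Q$ and $B=0$. Together with \eqref{eq:compare}, this gives
\[
\limsup U(t)\le\Theta(g\circ\Phi_{-t})+\eps\le1-c+\eps .
\]
Let $\vartheta>0$ be the harmonic measure of $I$, seen from $0$, in the strip slit along $I$. The maximum principle and Fatou's lemma yield $\Theta(\tilde g)=\limsup U(0)\le1+\eps-c\vartheta$. Letting $\eps\to0$, we obtain $\Theta(g)\le1-c\vartheta<g(\rho_0)$, so that $\rho_0\notin\cZ$.

\smallskip
\emph{Step 5: conclusion.}
By Steps 2 to 4 and the hypothesis, $\cZ$ contains no non-zero covector of $T^*M$. Let $\chi\in C([0,1])$ be equal to $1$ on $[1/5,1/2]$ and less than $1$ elsewhere, and let $g=\chi(\sprod\xi^{-2})$. Step~1 shows that $\Theta(g)<1$.

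On the other hand, if $\tilde\chi$ is a real polynomial with $\abs{\tilde\chi-\chi}\le\eps$, then $\tilde\chi(R)$ has symbol $\tilde\chi(\sprod\xi^{-2})$ and
\[
\norm{e^{\tau\tilde\chi(R)}f}\ge e^{\tau(1-\eps)}\norm{\mathbf 1_{[\Lambda,2\Lambda)}(\abs D)f}\ge e^{\tau(1-\eps-1/K)} .
\]
Hence $\Theta(g)\ge1$, a contradiction.
\end{proof}

\subsection{Conclusion of Theorem~\ref{thm:main}}
For the low frequencies we use a consequence of the elliptic interpolation inequality of Lebeau and Robbiano \cite{LR}, see also \cite{JL}. For every $a>0$ there are $C>0$ and $\vartheta\in(0,1)$ such that all finite sums $w$ of eigenfunctions of $\Delta_M$ satisfy
\begin{equation}\label{eq:interp}
\norm w\le C\norm w_{L^2(\omega)}^\vartheta\norm{e^{a\abs D}w}^{1-\vartheta}.
\end{equation}
This is their inequality for the harmonic function $\abs D^{-1}\sinh(s\abs D)w$ on $(0,a)\times M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
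Let $K$ be as in Proposition~\ref{prop:high}, and let $\mu\ge1$. Suppose that $f\in\cE_{\mu^2}$ satisfies $\norm f=1$ and $\norm f_{L^2(\omega)}\le e^{-A\mu}$ with $A\ge K$. It suffices to reach a contradiction when $A$ exceeds a constant independent of $\mu$.

For $\Lambda=2^jK^2\mu$, $j\ge0$, let $f_\Lambda=\mathbf 1_{[\Lambda,2\Lambda)}(\abs D)f$. Proposition~\ref{prop:high} with $\tau=\min(\Lambda/K,A\mu)$ gives
\[
\norm{f_\Lambda}\le e^{-\Lambda/K^2}\quad\text{if }\Lambda\le KA\mu,\qquad\norm{f_\Lambda}\le e^{-A\mu/K}\quad\text{if }\Lambda>KA\mu .
\]
Moreover $\norm{f_\Lambda}\le C\mu\Lambda^{-1/k}$ by \eqref{eq:sub}. Taking the geometric mean of the last two bounds, we see that $f^\sharp=\sum_{\Lambda>KA\mu}f_\Lambda$ satisfies $\norm{f^\sharp}\le C\mu e^{-A\mu/(2K)}$. With $a=1/(4K^2)$, the first bound shows that $w=f-f^\sharp$ satisfies $\norm{e^{a\abs D}w}\le Ce^\mu$. Therefore, by \eqref{eq:interp},
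\[
1\le\norm w+\norm{f^\sharp}\le Ce^\mu\bigl(\mu e^{-A\mu/(2K)}\bigr)^\vartheta+C\mu e^{-A\mu/(2K)},
\]
where $C$ and $\vartheta$ do not depend on $A$ or $\mu$. This is false for large $A$.
\end{proof}

\subsection{Levi forms of constant rank}\label{ssec:rank}
Suppose that the $X_j$ span a distribution of constant rank. The orthogonal projection $\xi^\perp$ of $\xi$ onto its annihilator then satisfies $\xi-\xi^\perp=\sum_jp_j\alpha_j$ with analytic one-forms $\alpha_j$. Taylor's formula shows that
\begin{equation}\label{eq:null}
\text{every element of $\cP$ that vanishes on $\{p=0\}$ belongs to $\cI$.}
\end{equation}
Let $e_i$ be the $i$-th elementary symmetric function of the eigenvalues of the non-negative matrix $-B^2$, with $e_0=1$. For $r\ge0$, the matrix
\begin{equation}\label{eq:Pi}
\Pi=\sum_{i=0}^re_{r-i}B^{2i}
\end{equation}
has entries in $\cP$. At a point where $B$ has rank $r$ we have $e_r>0$, and $\Pi=\prod(\beta+B^2)$, where $\beta$ runs over the non-zero eigenvalues of $-B^2$. So there $\Pi$ is $e_r$ times the orthogonal projection onto $\ker B$.

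\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $r$ be the rank of $B$ on $\Sigma$, and set $q_l=\sum_j\Pi_{lj}p_j$. On $\Sigma$ we have $\{q_l,p_i\}=(\Pi B)_{li}=0$, so $q_l$ satisfies \eqref{eq:regular} by \eqref{eq:null}. Along an abnormal extremal, differentiating $p=0$ gives $Bu=0$. Hence $\dot\rho=e_r^{-1}\sum_lu_lH_{q_l}$. By the orbit theorem \cite{Su}, the curve stays in one orbit of the family $(H_{q_l})_l$. This means that its endpoints are joined by a regular chain.
\end{proof}

\section{Proof of the negative null-controllability results}\label{sec:control}

Both results follow by testing the observability estimate on a wave packet, which a suitable weight separates from $\omega$.

\begin{lem}\label{lem:packet}
Let $g\in\cR^0$ be real and continuous on $\XX$, and let $\rho_0\in\Sigma$ and $\ell'>0$. Suppose that $g(\rho_0)<0$, and that $g>\ell'$ at all points of $\XX$ over $\overline\omega$. Then, for small $h$, there is $\varphi\in C^\infty(M)$ such that $u(t)=e^{-t\cL}\varphi$ satisfies, for $t\geq0$ and $1\le\tau\le s_0/h$,
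\[
\norm{e^{\tau G}\varphi}\le1,\qquad\norm{u(t)}\ge\tfrac12e^{-Ct/h},\qquad\norm{u(t)}_{L^2(\omega)}\le e^{-\tau\ell'+C\tau^2h}\norm{e^{\tau G}u(t)}.
\]
\end{lem}

\begin{proof}
Let $\varphi_0$ be a normalised Gaussian wave packet of width $\sqrt h$ at $\rho_0$, cut off in a chart. Then $\norm{(G-g(\rho_0))\varphi_0}\to0$, and $\norm{X\varphi_0}\le Ch^{-1/2}$ because $p(\rho_0)=0$. Take $\chi\in C_c^\infty((-\infty,0))$ with $0\le\chi\le1=\chi(g(\rho_0))$, and set $\varphi=\chi(G)\varphi_0$. The first bound is clear, and $\norm\varphi\to1$.

Since $[X_j,G]$ is uniformly bounded, so is $[X_j,\chi(G)]$, by Fourier inversion. Hence $\norm{X\varphi}\le Ch^{-1/2}$, and the second bound follows from Jensen's inequality for the spectral measure of $\cL$.

Finally, there is an analytic function $b$ on $M$ with $b\le g$ everywhere and $b\ge\ell'$ on $\omega$. The third bound follows by comparing $b$ and $g$ with \eqref{eq:compare}.
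\end{proof}

\subsection{The cost of fast controls}

\begin{lem}\label{lem:escape}
Let $0<\ell'<\ell(\rho_0,\omega)$. There is $g\in\cG$ as in Lemma~\ref{lem:packet} such that
\begin{equation}\label{eq:lip}
\sum_j\{p_j,g\}^2\le1+C\abs p^2\sprod\xi^{-2}\quad\text{on }T^*M.
\end{equation}
\end{lem}

\begin{proof}
Fix $\ell\in(\ell',\ell(\rho_0,\omega))$. Give $T^*M$ a complete metric that is locally equivalent to $\dd x^2+\sprod\xi^{-2}\dd\xi^2$. The fields $H_{p_j}$ are bounded for this metric. For $A\ge1$, let $d_A(\rho)$ be the infimum of
\[
\int\bigl(\abs u(1+A\abs p)+A\abs w\bigr)\,\dd t
\]
over all curves from $\rho_0$ to $\rho$ with velocity $\sum_ju_jH_{p_j}+w$. Curves for which this integral is at most $\ell+1$ stay in a fixed compact set. The function $d_A$ is locally Lipschitz, and $\abs{\{p,d_A\}}\le1+A\abs p$ almost everywhere.

We claim that $d_A>\ell$ over $\overline\omega$ for large $A$. Otherwise, for a sequence $A\to\infty$, there are curves ending over $\overline\omega$ with integral at most $\ell+1/A$. Parametrise them so that $\abs u+\abs w=1$. Their duration is at most $\ell+1/A$, and $\int\abs w\,\dd t$ and $\int\abs p\,\dd t$ are $O(1/A)$. Along a subsequence the curves converge uniformly and the controls $u$ converge weakly. The limit lies in $\{p=0\}$ and solves $\dot\rho=\sum_ju_jH_{p_j}$ with $\abs u\le1$. It avoids the zero section, since this equation is linear in $\xi$. So it is an abnormal extremal of length at most $\ell$, a contradiction.

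Fix such an $A$. The function $g_0=\min(d_A,\ell)$ vanishes at $\rho_0$, and equals $\ell$ over $\overline\omega$ and outside a compact set. Mollify $g_0-\ell$ in charts, and then approximate by elements of $\cG$. For any $\eps>0$ this produces $\tilde g\in\cG$ with $\abs{\tilde g-g_0}\le\eps$ and $\abs{\{p,\tilde g\}}\le1+\eps+C\abs p\sprod\xi^{-1}$. For small $\eps$, the function $g=(\tilde g-2\eps)/(1+2\eps)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
If $\ell(\omega)=0$, the claim holds because constants are solutions. Otherwise let $0<\ell'<\ell(\rho_0,\omega)$, and take $g$ from Lemma~\ref{lem:escape} and $u$ from Lemma~\ref{lem:packet}. We choose
\[
\tau=\frac{\ell'}{2T},\qquad h=T^{3/2},\qquad T\to0^+,
\]
so that $\tau h\to0$. By \eqref{eq:lip} and (A3),
\[
\sum_j\norm{W_jv}^2\le(1+Ch)\norm v^2+Ch^2\norm{Xv}^2 .
\]
Lemma~\ref{lem:form}\,$(i)$ therefore gives $\re\sprod{\cL_\tau v,v}\ge-(1+o(1))\tau^2\norm v^2$. Since $v=e^{\tau G}u$ solves $\partial_tv+\cL_\tau v=0$, we obtain for $0\le t\le T$
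\[
\norm{u(t)}_{L^2(\omega)}\le\exp\bigl(-\tau\ell'+\tau^2T+o(1/T)\bigr)=\exp\Bigl(-\frac{\ell'^2+o(1)}{4T}\Bigr).
\]
On the other hand, $\norm{u(T)}\ge\frac12e^{-C/\sqrt T}$. Hence $\liminf T\log C_\obs(T)\ge\ell'^2/4$, and we let $\ell'$ increase to $\ell(\omega)$. The last assertion of the theorem follows from \eqref{eq:cost}.
\end{proof}

\subsection{Positive minimal times}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We construct a weight to which Lemma~\ref{lem:form}\,$(ii)$ applies. Let $N_x=\{u\in\RR^m\colon\sum_ju_jX_j(x)=0\}$, a space of dimension $m-r$. As the rank is constant, each $u\in N_x$ extends to a local relation $\sum_ju_jX_j=0$. Consequently $\sum_ju_jH_{p_j}=0$ on $\Sigma$ over $x$. In particular $N_x\subset\ker B$, with equality on $\Sigma'=\Sigma\cap\{e_r\ne0\}$. The set $\Sigma'$ contains $\rho_0$, so it is dense in the connected analytic manifold $\{p=0\}$. With $\Pi$ as in \eqref{eq:Pi}, it follows that $\Pi\{p,a\}=0$ on $\Sigma'$ for every smooth function $a$.

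Choose an analytic function $b$ on $M$ that is positive on $\overline\omega$ and negative at the base point of $\rho_0$. Let $g_0=be_r^2\sprod\xi^{-2n}$ with $n$ large. Then $\{p,g_0\}=e_rw$, where the vector $w$ has entries in $\cR^0$, and $\Pi w=0$ on $\Sigma'$. Writing $\Pi=e_r+B^2\Pi'$ and $c=B\Pi'w$, we get $e_rw+Bc=0$ on $\Sigma'$. Thus
\[
g_1=g_0+\sum_jc_jp_j
\]
satisfies $\{p_i,g_1\}=0$ on $\Sigma'$, hence on $\{p=0\}$. For large $n$, the function $g_1$ tends to zero at infinity, and $\{g_1,p_i\}\in\cJ$ by \eqref{eq:null}.

Set $3\kappa=-g_1(\rho_0)>0$. Over $\overline\omega$, the set $\{g_1\le-\kappa\}$ is compact and disjoint from $\{p=0\}$. Therefore, for large $A$, the function
\[
g=g_1+A\abs p^2\sprod\xi^{-4}+2\kappa
\]
satisfies the hypotheses of Lemma~\ref{lem:packet} with $\ell'=\kappa/2$. It also still satisfies $\{g,p_i\}\in\cJ$.

Take $\tau=s/h$ with $s>0$ small and fixed. Lemma~\ref{lem:form}\,$(ii)$ gives $\norm{e^{\tau G}u(t)}\le e^t$. By Lemma~\ref{lem:packet},
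\[
\norm{u(t)}_{L^2(\omega)}\le e^{t}e^{-s\kappa/(4h)},\qquad\norm{u(T)}\ge\tfrac12e^{-CT/h}.
\]
Letting $h\to0$ shows that $C_\obs(T)=+\infty$ for $T<T_*:=s\kappa/(4C)$.
\end{proof}

\appendix
\section{Iterated commutators}\label{sec:app}

Here we prove Lemma~\ref{lem:conj}. We call \emph{letters} the number $h$ and the operators $R$, $hZ_iR$ and $h^2Z_iZ_jR$, to which we give the orders $0$, $-2$, $-1$ and $0$. They are uniformly bounded on $L^2(M)$. After multiplication by a constant, we may assume that their norms are at most $1$.

\begin{lem}\label{lem:letters}
The algebra $\cA^0$ is generated by the letters and the analytic functions.
\end{lem}

\begin{proof}
Every element of $\cA^0$ is a sum of products, of total order at most $0$, of letters, analytic functions and free factors $hZ_i$. The commutator of $hZ_i$ with a function is $h$ times a function, and $[hZ_i,hZ_j]$ is $h$ times a combination of the $hZ_l$. Also $[hZ_i,R]=hRDR$ with $D\in\Diff^2$. Hence the commutator of $hZ_i$ with a letter is a sum of products of letters and functions, of no higher order than that letter.

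As long as a product contains a free factor $hZ_i$, it also contains a letter of negative order. Move $hZ_i$ to the immediate left of this letter and absorb it. The resulting product and all commutator terms have total order at most $0$ and fewer free factors. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conj}]
We may regard $M$ as a closed analytic submanifold of a torus $\TT^N$. By Cartan's extension theorem \cite{Ca}, every analytic function on $M$ is the restriction of an analytic function on $\TT^N$. It is therefore a sum $\sum_\kappa c_\kappa e^{i\kappa\cdot x}$ with exponentially decaying coefficients.

A \emph{word} $w$ is a formal finite product of letters and exponentials $e^{i\kappa\cdot x}$, $\kappa\in\RR^N$. Its weight $\abs w$ is the number of its letters plus the sum of the $\abs\kappa$. For $r\ge0$ and a family $A=(A_h)$ of operators, set
\[
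\norm A_r=\inf\Bigl\{\int e^{r\abs w}\,\dd\abs\beta(w)\colon A=\int w\,\dd\beta(w)\Bigr\},
\]
where $\beta$ runs over the $h$-independent complex measures on the set of words. This quantity is submultiplicative and dominates $\sup_h\norm{A_h}$. By Lemma~\ref{lem:letters}, every $A\in\cA^0$ has $\norm A_r<\infty$ for small $r>0$.

Consider the derivation $\delta=h^{-1}[G,\cdot\,]$. By (A1) it maps $\cA^1$ into $\cA^0$. Choose $r_0>0$ such that $\norm\cdot_{r_0}$ is finite on $\delta A$, on the $\delta x_l$, and on the images under $\delta$ of the finitely many letters. Duhamel's formula reads
\[
\delta(e^{i\kappa\cdot x})=i\sum_l\kappa_l\int_0^1e^{i\sigma\kappa\cdot x}\,(\delta x_l)\,e^{i(1-\sigma)\kappa\cdot x}\,\dd\sigma .
\]
Together with the Leibniz rule, it gives $\norm{\delta w}_r\le C\abs we^{r\abs w}$ for every word $w$ and $0\le r\le r_0$. Consequently,
\[
\norm{\delta A'}_{r'}\le\frac C{r-r'}\norm{A'}_r,\qquad0\le r'<r\le r_0 .
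\]
Applying this $n$ times with equal steps, we obtain
\[
\norm{\delta^{n+1}A}\le(Cn/r_0)^n\norm{\delta A}_{r_0}\le C_1^{n+1}\,n! .
\]
For fixed $h$, the operators $G$ and $\delta A$ are bounded, and
\[
e^{sG/h}Ae^{-sG/h}-A=\int_0^se^{\sigma G/h}(\delta A)e^{-\sigma G/h}\,\dd\sigma=\sum_{n\ge0}\frac{s^{n+1}}{(n+1)!}\,\delta^{n+1}A .
\]
This proves the estimate for $\abs s\le1/(2C_1)$. The uniformity follows because $\delta A$ is bilinear in $(G,A)$.
\end{proof}

\end{document}
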